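\documentclass[amsmath,amssymb]{revtex4}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Effect of Frozen Disorder of Arbitrary Strength on the Critical Behavior
of Ising Systems with Long-Range Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A rigorous description is given of the phase transition in an Ising ferromagnet with independent random couplings of order $|x-y|^{-d-\sigma}$ for $0<\sigma<d/3$, that is, for $\sigma<1$ in three dimensions. Neither replicas nor a small parameter are used, and the bonds may be diluted to any concentration. Flow equations for the susceptibility and its moments are derived with controlled errors. It is proved that the transition is sharp and continuous, with the exponents $\gamma=1$, $\beta_M=1/2$, $\delta=3$ and, when $\sigma<2$, $\eta=2-\sigma$ and $\nu=1/\sigma$. In this range, frozen bond disorder of any strength neither changes the critical behavior nor smears the transition.
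\end{abstract}

\maketitle

According to the renormalization group \cite{FMN,Sak}, a homogeneous Ising system whose interaction decays as $|x|^{-d-\sigma}$, $\sigma<2$, has classical exponents for $\sigma<d/2$ and nonclassical ones for $\sigma>d/2$. The classical behavior has been proved for reflection-positive interactions \cite{AF88} and for sufficiently spread-out ones \cite{HHS}. Both proofs require translation-invariant couplings.

Frozen disorder in such systems has been treated by field theory. A two-loop calculation for $d=3$ \cite{Belim} led to the conclusion that disorder changes the exponents for $\sigma\ge1.8$ and smears the transition for all smaller $\sigma$. The most advanced, three-loop, analysis \cite{SD} finds instead a random fixed point above $\sigma=3/2$ and classical exponents below it, as the Harris criterion \cite{ABH} suggests. These calculations are expansions in weak disorder. They control neither strong disorder nor the rare, strongly coupled regions that cause Griffiths singularities and smearing \cite{Vojta}. To our knowledge, the exponents of such a system have not been determined rigorously for any $\sigma$.

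In the present paper they are determined for $\sigma<d/3$ and random bonds of arbitrary strength. The results are collected in Eqs.~(\ref{R1})--(\ref{R3}). The flow in a cutoff of the interaction, and the bootstrap that controls it, are taken from Hutchcroft's work on long-range percolation \cite{Hut}, where it is noted that they carry over to the homogeneous Ising model. What is new here is the treatment of the disorder, together with a concavity argument that carries the saturation of the magnetization along the flow.

The Hamiltonian, in units of the temperature $1/\beta$, is
\begin{equation}\label{H}
H=-\sum_{\{x,y\}}K_{xy}s_xs_y-h\sum_xs_x,\qquad K_{xy}=\beta J_{xy},
\end{equation}
where $s_x=\pm1$, $x\in\mathbb Z^d$ and $h\ge0$. The couplings of different bonds $\{x,y\}$ are independent, the distribution of $J_{xy}$ depends only on $x-y$, and
\begin{equation}\label{J}
0\le J_{xy}\le C_0|x-y|^{-d-\sigma},\qquad \E J_{xy}\ge c_0|x-y|^{-d-\sigma}.
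\end{equation}
Here $\E$ is the disorder average, $|\cdot|$ is the maximum norm, and $c_0,C_0$ are arbitrary positive constants. This is disorder of the random-temperature type. An example is a power-law interaction in which each bond is kept with any probability $p>0$. Throughout,
\[
\sigma>0,\qquad \theta=d-3\sigma>0.
\]
The letters $c,C$ denote positive constants that depend only on the model and on the order of any moment involved. The signs $\lesssim$, $\gtrsim$ and $\asymp$ denote inequalities up to such constants.

Thermal averages are taken in a box $\Lambda$ with free boundary, and then $\Lambda\uparrow\mathbb Z^d$. We write $s_A=\prod_{x\in A}s_x$, $S_A=\sum_{x\in A}s_x$ and
\[
G(x,y)=\la s_xs_y\ra_{h=0},\quad X_x=\sum_yG(x,y),\quad g(x)=\E G(0,x),\quad \chi=\E X_0,\quad M=\E\la s_0\ra .
\]
The critical point is defined as $\beta_c=\sup\{\beta:\chi<\infty\}$. The same notation is used for auxiliary systems with $K_{xy}=\lambda(x-y)J_{xy}$, where $\lambda$ is nonrandom and $0\le\lambda\le\beta$.

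The following standard facts hold for each realization of the couplings. By the Griffiths inequalities \cite{Gri}, $\la s_A\ra$ is nonnegative and nondecreasing in the couplings, and $\la s_As_B\ra\ge\la s_A\ra\la s_B\ra$. At $h=0$ the connected four-point function obeys the Lebowitz inequality \cite{Leb} and the tree bound \cite{Aiz},
\begin{equation}\label{tree}
0\le-U_4(x_1,x_2,x_3,x_4)\le2\sum_w\prod_{i=1}^4G(x_i,w).
\end{equation}
For the disorder we use the Harris inequality \cite{TEH}: nondecreasing functions of independent variables are positively correlated. In particular, let $\Phi\ge0$ be nonincreasing in the couplings of some set of bonds, and let $Y\ge0$ be a nondecreasing function of those couplings alone. Conditioning on the other couplings gives
\begin{equation}\label{harris}
\E[\Phi Y]\le\E\Phi\;\E Y .
\end{equation}

The disorder is averaged with the help of the backbone expansion \cite{Aiz,AF86}. Let $h=0$, let $E$ be a set of bonds in $\Lambda$, and put $z_e=\tanh K_e$. Deleting a bond means setting $z_e=0$. Then $\la s_A\ra_E=Z_A(E)/Z_\emptyset(E)$, where $Z_A(E)$ is the sum of $\prod_{e\in F}z_e$ over the sets $F\subset E$ whose sites of odd degree form $A$.

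Fix an ordering of the bonds. A set $F$ and a starting site define a walk: at each site the bonds not yet inspected are inspected in order, and the first one belonging to $F$ is crossed. By a path we mean a possible initial part $\omega$ of such a walk. It determines the set $\bar\omega$ of inspected bonds, and the walk begins with $\omega$ exactly when $F\cap\bar\omega=\omega$. If $\omega$ runs from $x$ to $y$, these $F$ therefore contribute $\rho_E(\omega)\la s_As_xs_y\ra_{E\setminus\bar\omega}$ to $\la s_A\ra_E$, where
\[
\rho_E(\omega)=\frac{Z_\emptyset(E\setminus\bar\omega)}{Z_\emptyset(E)}\prod_{e\in\omega}z_e,\qquad
\rho_E(\omega\omega')=\rho_E(\omega)\rho_{E\setminus\bar\omega}(\omega').
\]
Let $P(x,y)$ be the set of paths from $x$ that reach $y$ only at their end, and let $P(x)=\bigcup_yP(x,y)$. A walk started in $A$ cannot stop before it reaches another site of $A$. Hence $G_E(x,y)=\sum_{\omega\in P(x,y)}\rho_E(\omega)$ and, for distinct sites,
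\begin{equation}\label{four}
\la s_{x_1}s_{x_2}s_{x_3}s_{x_4}\ra_E=\sum_{j=2}^4\ \sideset{}{'}\sum_{\omega\in P(x_1,x_j)}\rho_E(\omega)\,G_{E\setminus\bar\omega}(x_k,x_l).
\end{equation}
Here $x_k,x_l$ are the two remaining sites, and the prime excludes the paths that visit either of them.

The essential property is that \emph{$\rho_E(\omega)$ is nonincreasing in every coupling that does not lie on $\omega$}. For a bond of $\bar\omega$ this is clear. For the other bonds it follows from the Griffiths inequalities, since $Z_\emptyset(E)/Z_\emptyset(E\setminus\bar\omega)=\la\prod_{uv\in\bar\omega}(1+z_{uv}s_us_v)\ra_{E\setminus\bar\omega}$. Inequality (\ref{harris}) therefore separates a path from the correlations in its complement. We need three consequences.

First, (\ref{harris}) applied to (\ref{four}) bounds the averaged four-point function by the sum of the three products $gg$. For coinciding sites this bound is trivial. Thus, for every finite set $Q$,
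\begin{equation}\label{gauss}
\E\la S_Q^4\ra\le3\big(\E\la S_Q^2\ra\big)^2 .
\end{equation}

Second, let $V(\omega)$ be the set of sites visited by $\omega$, and let $n=|V(\omega)|$. Mark $j$ of these sites other than the initial one, and cut $\omega$ at its first visits to them. The sum over the last of the $j+1$ pieces is at most a local susceptibility $X$ in the complement of the bonds inspected earlier, so (\ref{harris}) replaces it by $\chi$. Repeating this for each piece gives $\sum_{\omega\in P(x)}\binom{n-1}{j}\E\rho(\omega)\le\chi^{j+1}$. Hence, with $\zeta=1+1/(2\chi)$,
\begin{equation}\label{len}
\sum_{\omega\in P(x)}n^2\,\E\rho(\omega)\le6\chi^3,\qquad
\sum_{\omega\in P(x)}\zeta^{\,n-1}\,\E\rho(\omega)\le2\chi .
\end{equation}

Third, let $V$ be a set of sites and $E_V$ the set of bonds with no end in $V$. Let $G^V(v,y)$ be the correlation function with the other bonds deleted, taken to be zero if $v$ or $y$ lies in $V$. Put $\hat z_{aw}=\beta C_0|a-w|^{-d-\sigma}\ge z_{aw}$ and $B=\sum_{w\ne a}\hat z_{aw}$. If $\Phi\ge0$ is nonincreasing in the couplings of $E_V$, then
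\begin{equation}\label{hit}
\E\Big[\Phi\sum_{v,y}(G-G^V)(v,y)\Big]\le|V|^2(1+B\chi)^2\,\E\Phi .
\end{equation}

To prove this, consider the paths $\omega$ from a site $v\notin V$, stopped at their first entry into $V$. Those whose last bond is $wa$ only gain weight when all other bonds touching $V$ are deleted, and their weights then add up to $z_{wa}G_E^V(v,w)$. So, for every $E$,
\[
\sum_{v\notin V}\sum_\omega\rho_E(\omega)\le N_E:=\sum_{a\in V}\sum_{v,w\notin V}\hat z_{aw}G_E^V(v,w).
\]
The quantity $N_E$ is a nondecreasing function of the couplings of $E\cap E_V$ alone, and $\E N_E\le|V|B\chi$. A path from outside $V$ to $a\in V$ begins with such an $\omega$, and its continuations contribute at most 1. Hence $\sum_yG_E(a,y)\le|V|+N_E$ for $a\in V$. The paths from $v$ to $y$ that avoid $V$ contribute at most $G^V(v,y)$. Cutting the others at their first entry, we obtain
\[
\sum_{v,y}(G-G^V)(v,y)\le|V|(|V|+N_E)+\sum_{v\notin V}\sum_\omega\rho_E(\omega)\big(|V|+N_{E\setminus\bar\omega}\big).
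\]
Multiply by $\Phi$. Apply (\ref{harris}) first to $N_{E\setminus\bar\omega}$ with the weight $\Phi\rho_E(\omega)$, and then to $N_E$ with the weight $\Phi$. This gives (\ref{hit}).

By (\ref{four}),
\[
-U_4(x_1,x_2,x_3,x_4)\le\sum_{j=2}^4\sum_{\omega\in P(x_1,x_j)}\rho(\omega)\,(G-G^{V(\omega)})(x_k,x_l).
\]
This also holds when two sites coincide, since $-U_4(a,a,x,y)=2G(a,x)G(a,y)$. Together with (\ref{len}) and (\ref{hit}) it yields
\begin{equation}\label{U}
\sum_{x,u,v}\E|U_4(0,x,u,v)|\le C(1+\beta)^2\chi^5 .
\end{equation}

Derivatives with respect to a coupling are averaged in a similar way. Represent the field by bonds to an extra site $*$. For $x\ne y$, the switching lemma for random currents \cite{Aiz,AF86} and conditioning on the cluster $\mathcal C$ of $x$ give
\[
\la s_xs_y;s_us_v\ra=\sum_{\mathcal C\not\ni y,v}W_u(\mathcal C)\la s_vs_y\ra_{\mathcal C^c}+(u\leftrightarrow v),\qquad
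\sum_{\mathcal C\not\ni y}W_u(\mathcal C)=\la s_xs_u\ra-\la s_xs_y\ra\la s_ys_u\ra .
\]
Here $W_u(\mathcal C)$ is $Z^{-2}$ times the weight of the pairs of currents, with sources $\{x,u\}$ and $\emptyset$, in which the cluster of $x$ is $\mathcal C$. It equals $(Z_{\mathcal C^c}/Z)^2$ times a function of the couplings inside $\mathcal C$. Like $\rho$, it is therefore nonincreasing in all other couplings, including $J_{uv}$. Applying (\ref{harris}), first at $h=0$ and then with $y=*$, we find in $\Lambda$
\begin{align}
\E\big[J_{uv}\la s_xs_y;s_us_v\ra\big]&\le\E J_{uv}\,\big[\E G(x,u)\,\E G(v,y)+(u\leftrightarrow v)\big],\label{d1}\\
\E\big[J_{uv}\la s_x;s_us_v\ra\big]&\le\E J_{uv}\,\big[\E\la s_x;s_u\ra\,\E\la s_v\ra+(u\leftrightarrow v)\big].\label{d2}
\end{align}

We can now derive the flow equations. Let $\lambda$ increase with a parameter $s$, and let a dot denote $d/ds$. Put $\tau=\sum_y\E\dot K_{0y}$, and let $k$ be a nonrandom bound on $\dot K_{xy}$. Then
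\begin{equation}\label{flow}
\tau-Ck(1+\beta)^2\chi^3\le-\frac{d}{ds}\frac1\chi\le\tau .
\end{equation}
Indeed, by (\ref{d1}) the derivative of $\max_x\E X_x$ in $\Lambda$ is at most $\tau$ times its square. Its reciprocal is thus Lipschitz uniformly in $\Lambda$. This proves the right inequality and shows that $1/\chi$ is continuous, also where $\chi$ becomes infinite. The left inequality, valid where $\chi<\infty$, follows from
\begin{equation}\label{Xdot}
\dot X_0=\sum_{u,v}\dot K_{uv}\Big[G(0,u)X_v+\frac12\sum_xU_4(0,x,u,v)\Big].
\end{equation}
By the Harris inequality, the mean of the first term is at least the corresponding sum of products of means, which increases to $\tau\chi^2$ as $\Lambda\uparrow\mathbb Z^d$. The second term is bounded by (\ref{U}). Here and below, differential inequalities are derived in $\Lambda$, with the error terms bounded by infinite-volume quantities, and are integrated before the limit is taken.

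Inequality (\ref{d2}) gives a disordered version of the extrapolation principle of \cite{AF86}. Let the couplings be raised from $K$ to $K'$ by increasing $\lambda$, and let $T=\sum_y\E(K'-K)_{0y}$. Then, for $h,\mu\ge0$,
\begin{equation}\label{ext}
M(h+T\mu)\le\mu\quad\Longrightarrow\quad M'(h)\le\mu .
\end{equation}
To see this, take the couplings $K+s(K'-K)$ and the field $h+(1-s)T\mu$, with $0\le s\le1$. By (\ref{d2}), the derivative of $\E\la s_x\ra$ is at most $T(\max_v\E\la s_v\ra-\mu)\sum_u\E\la s_x;s_u\ra$. The positive part of $\max_v\E\la s_v\ra-\mu$ vanishes at $s=0$, so by Gronwall's inequality it vanishes throughout.

Let us introduce the cutoff $r\ge1$ by
\[
K^{(r)}_{xy}=\beta J_{xy}\min\{1,\,2(1-|x-y|/r)_+\},\qquad s=\ln r .
\]
At $r=1$ the spins are free, and $r\to\infty$ restores (\ref{H}). By (\ref{J}), $\tau\asymp\beta r^{-\sigma}$ and $k\lesssim\beta r^{-d-\sigma}$. The mean strength of the removed couplings is $T(r)=\int_r^\infty\tau\,d\ell/\ell\asymp\beta r^{-\sigma}$. The left side of (\ref{flow}) is at least $\tau/2$ as long as
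\[
\chi\le\Xi(r):=c(1+\beta)^{-2/3}r^{d/3}.
\]
Choose $A_0$ so that $\int_r^{2r}\tau\,d\ell/\ell>2\beta r^{-\sigma}/A_0$. Since $\sigma<d/3$, there is $r_0(\beta)$ such that $\Xi(r)\ge A_0(2r)^\sigma/\beta$ for $r\ge r_0$. For such $r$,
\begin{equation}\label{boot}
\chi(\beta,r)\ge A_0r^\sigma/\beta\quad\Longrightarrow\quad\chi(\beta,2r)\ge\Xi(r)\ge A_0(2r)^\sigma/\beta ,
\end{equation}
because otherwise (\ref{flow}) would make $1/\chi(\beta,2r)$ negative. Iteration of (\ref{boot}) gives $\chi(\beta)=\infty$. Hence $\chi(\beta,r)<A_0r^\sigma/\beta$ for all $\beta<\beta_c$ and $r\ge r_0$. For large $\beta$ one can take $r_0=1$, and the premise of (\ref{boot}) holds at $r=1$, so $\beta_c<\infty$. The right inequality in (\ref{flow}), with $s=\beta$, gives $\beta_c>0$, $\chi(\beta_c)=\infty$ and
\begin{equation}\label{chilow}
\chi(\beta)\gtrsim(\beta_c-\beta)^{-1}\qquad(\beta<\beta_c).
\end{equation}

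From now on $\beta_c/2\le\beta\le2\beta_c$. A pair $(\beta,r)$ will be called \emph{regular} if $\chi(\beta,r)\le Ar^\sigma$. By the above, and by continuity at $\beta_c$, the constant $A$ can be fixed so that all pairs with $\beta\le\beta_c$ are regular. We also require $Ar^\sigma[T(r)-T(2r)]\ge8$. For a regular pair,
\begin{equation}\label{IR}
\chi(\beta,\ell)\lesssim\ell^\sigma\qquad(1\le\ell\le r).
\end{equation}
Indeed, the premise of (\ref{boot}) at some $\ell\in[r_0,r/2]$ would give $\chi(\beta,r)\ge\Xi(r/4)$, which exceeds $Ar^\sigma$ for large $r$. The remaining cases follow from monotonicity in $\ell$. The relative error in (\ref{flow}) is therefore $O(r^{-\theta})$, and integration from $r$ to infinity at $\beta_c$ yields
\begin{equation}\label{crit}
T(r)-Cr^{-\sigma-\theta}\le1/\chi(\beta_c,r)\le T(r).
\end{equation}

Next we show that rare regions do not dominate the susceptibility. For regular pairs and every integer $q\ge1$,
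\begin{equation}\label{mom}
\E X_0^q\lesssim\chi^q .
\end{equation}
By (\ref{Xdot}) and (\ref{tree}), the derivative of $\E X_0^q$ is at most $q\sum_{u,v}\E[X_0^{q-1}G(0,u)\dot K_{uv}X_v]$. Expand $X_0^{q-1}G(0,u)$ in $q$ paths $\omega_i\in P(0)$, the last of which ends at $u$. Put $\Phi=\prod_i\rho(\omega_i)$ and $V=\bigcup_iV(\omega_i)$, and split $X_v$ into $\sum_yG^V(v,y)$ and a remainder. The first part vanishes unless $v\notin V$. In that case the bond $uv$ lies on none of the paths, so by (\ref{harris}) the sum over $v$ contributes at most $\tau\chi\,\E\Phi$. The remainder is bounded by (\ref{hit}). Hence
\begin{equation}\label{momflow}
\frac{d}{ds}\ln\E X_0^q\le q\tau\chi+Ck\chi^2\,\overline{|V|^2},
\end{equation}
where the bar denotes the average over the $q$ paths with the weights $\E\Phi/\E X_0^q$.

A crude bound on the moments suffices to estimate this average. A path from $0$ to $x$ has $n-1\ge|x|/r$, so (\ref{len}) gives $g(x)\le2\chi\zeta^{-|x|/r}$. Since $G\le1$, Minkowski's inequality gives $(\E X_0^p)^{1/p}\le\sum_xg(x)^{1/p}\lesssim\chi(r\chi)^d$ for every $p\ge1$. Let $n_1=|V(\omega_1)|$. Using $\E X_0^q\ge1$, the Schwarz inequality twice, and (\ref{len}), we obtain
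\[
\overline{\zeta^{(n_1-1)/2}}\le\E\Big[X_0^{q-1/2}\Big(\sum_{\omega\in P(0)}\rho(\omega)\zeta^{\,n-1}\Big)^{1/2}\Big]\le\big(2\chi\,\E X_0^{2q-1}\big)^{1/2}\le(2r\chi)^C .
\]
As $\zeta^\chi\ge3/2$, the event $n_1-1>y\chi$ has weight at most $(2r\chi)^Ce^{-cy}$. Therefore $\overline{|V|^2}\le q^2\,\overline{n_1^2}\lesssim\chi^2\ln^2(2r\chi)$. On the other hand, (\ref{flow}) gives $d\ln\chi/ds\ge\tau\chi-Ck\chi^4$. The leading terms cancel in the ratio $\E X_0^q/\chi^q$, which equals 1 at $r=1$. By (\ref{IR}) and (\ref{momflow}), its logarithm is at most $C\int_1^\infty\ell^{-\theta}\ln^2(2\ell)\,d\ell/\ell<\infty$. This proves (\ref{mom}). By monotone convergence, (\ref{mom}) also holds without the cutoff for $\beta<\beta_c$.

For a translation-covariant random field $Y_x\ge0$, write $Y\prec y$ if $\E Y_0^q\lesssim y^q$ for every $q$. Such bounds can be multiplied, by H\"older's inequality. Moreover, $Y\prec y$ implies $GY\prec\chi y$ for a regular pair, because Jensen's inequality, the Schwarz inequality and translation invariance give
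\[
\E(GY)_0^q\le\E\Big[X_0^{q-1}\sum_xG(0,x)Y_x^q\Big]\le\big(\E X_0^{2q-1}\big)^{1/2}\big(\E[X_0Y_0^{2q}]\big)^{1/2}.
\]
At the cutoff $\ell$, (\ref{tree}) gives $0\le\dot G(0,x)\le(G\dot KG)(0,x)\le kX_0X_x$. The kernel $\dot K$ is bounded by a nonrandom kernel of total mass $C\ell^{-\sigma}$. Consequently $\sum_x\dot G(0,x)^2\le kX_0\,(G\dot KGX)_0\prec\ell^{2\sigma-d}$. Integrating with Minkowski's inequality, we find for regular $(\beta,r)$ and $\ell\le r$
\begin{equation}\label{bub}
D_\ell:=\sum_x\big[G^{(r)}(0,x)-G^{(\ell)}(0,x)\big]^2\prec\ell^{2\sigma-d}.
\end{equation}
The case $\ell=1$ gives $\E\sum_xG(0,x)^2\lesssim1$. By the Lebowitz and Schwarz inequalities the specific heat is at most a constant times this sum, as in \cite{Sok}. It is thus bounded for $\beta<\beta_c$.

The exponent $\gamma$ is found by varying $\beta$ at fixed $r$, in the spirit of \cite{Aiz}. Every bond contributes nonnegatively to $\partial\chi/\partial\beta$, so we may keep only those with $\ell/2<|u-v|\le\ell$, where $\ell\le r/2$ is an integer. In (\ref{Xdot}) we now bound $U_4$ by (\ref{tree}) and translate the vertex $w$ to the origin:
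\[
\frac{\partial\chi}{\partial\beta}\ge c\,\ell^{-\sigma}\chi^2-C\ell^{-d-\sigma}\,\E[X_0^2Y_0],\qquad Y_0=\sum_{|u-v|\le\ell}G(0,u)G(0,v).
\]
Divide the lattice into cubes of side $\ell$, and apply the Schwarz inequality to $G-G^{(\ell)}$ in each cube. This gives $Y_0\lesssim(X_0^{(\ell)})^2+\ell^dD_\ell\prec\ell^{2\sigma}$. The ratio of the negative term to the positive one is therefore at most $C\ell^{2\sigma-d}$. Fixing a large $\ell$, we conclude that
\begin{equation}\label{gam}
-\frac{\partial}{\partial\beta}\frac1{\chi(\beta,r)}\ge c
\end{equation}
for all regular pairs with sufficiently large $r$. Integration up to $\beta_c$ and the limit $r\to\infty$ give the converse of (\ref{chilow}), so $\chi\asymp(\beta_c-\beta)^{-1}$.

The spatial decay of the correlations is obtained for $\beta\le\beta_c$ and $\sigma<2$. By (\ref{d1}), $\dot g\le g*\E\dot K*g$, where all three functions are even. The second moment $\chi_2=\sum_x(x\cdot x)g(x)$ therefore satisfies $\dot\chi_2\le2\tau\chi\chi_2+Cr^2\tau\chi^2$. Combining this with (\ref{flow}) gives
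\[
\frac{d}{ds}\frac{\chi_2}{\chi^2}\le Cr^{-\theta}\frac{\chi_2}{\chi^2}+Cr^{2-\sigma},
\]
whence $\chi_2\lesssim r^{2-\sigma}\chi^2\lesssim r^2\chi$. Thus at least half of $\chi(\beta,r)$ comes from $|x|\le Cr$. Also, $1/\chi(\beta,r)\le1/\chi(\beta)+T(r)$ by (\ref{flow}). Taking $r$ proportional to $L$, we obtain $\sum_{|x|\le L}g(x)\gtrsim\min\{L^\sigma,\chi\}$ for the system without cutoff. Conversely, $\dot g(x)\le k\chi^2\lesssim r^{\sigma-d}$, so this sum is at most $\chi(\beta,L)+CL^d\int_L^\infty r^{\sigma-d}\,dr/r\lesssim L^\sigma$. It is also at most $\chi$. Hence
\begin{equation}\label{eta}
\sum_{|x|\le L}g(x)\asymp\min\{L^\sigma,\chi\}\qquad(L\ge1).
\end{equation}

We turn to the magnetization. By the Lee--Yang theorem, $Z(h)/Z(0)=\prod_j(1+h^2/a_j^2)$ in $\Lambda$, with real $a_j$ \cite{LY,New}. Hence $\la S_\Lambda\ra=\sum_j2h/(a_j^2+h^2)$, and the sum of $U_4$ over $\Lambda^4$ equals $-12\sum_ja_j^{-4}$. Averaging, dividing by $|\Lambda|$ and using (\ref{tree}), we obtain
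\begin{equation}\label{LYb}
\chi h-\tfrac13h^3\,\E X_0^4\le M(h)\le\chi h .
\end{equation}
By (\ref{mom}), it follows that $M(h)\ge\chi h/2$ for $h\le c\chi^{-3/2}$. For $\beta\le\beta_c$ and small $h$, lower the inverse temperature until $\chi$ equals $\min\{\chi(\beta),ch^{-2/3}\}$. Monotonicity then gives
\begin{equation}\label{Mlow}
M(\beta,h)\gtrsim\min\{\chi(\beta)h,\ h^{1/3}\}.
\end{equation}

The same representation shows that $\Psi(h)=h/M(h)$ is a nondecreasing concave function of $h^2$, with $\Psi(0+)=1/\chi$. Indeed, any positive mixture $f(y)$ of the functions $(a^2+y)^{-1}$ satisfies $2f'^2\le ff''$, by the Schwarz inequality. This concavity yields the upper bound on $M$. Let the index $n$ refer to the system with $\beta=\beta_c$ and $r=2^n$, and put $y_n=2^{-n\theta/2}$ and $p_n=y_n/\chi_n$. By (\ref{crit}),
\begin{equation}\label{pn}
0\le T_n-1/\chi_n\le C_1y_np_n,\qquad c\le p_{n+1}/p_n\le2^{-\theta/2}.
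\end{equation}
We construct numbers $\mu_n\lesssim p_n^{1/2}$ such that
\begin{equation}\label{sat}
M_n(b_n)\le\mu_n,\qquad b_n=(1/\chi_n+p_n)\mu_n .
\end{equation}

For a large fixed initial $n$, take $\mu_n=1$. Suppose that (\ref{sat}) holds, so that $\Psi_n(b_n)\ge1/\chi_n+p_n$. Define $\kappa$ by $\kappa^2=p_{n+1}/p_n+C_1y_n$, which is at most 1 for large $n$. Concavity gives $\Psi_n(\kappa b_n)\ge1/\chi_n+\kappa^2p_n$, that is,
\[
M_n(\kappa b_n)\le\mu_{n+1}:=\frac{\kappa b_n}{1/\chi_n+\kappa^2p_n}\le\kappa(1+y_n)\mu_n .
\]
By (\ref{pn}),
\[
\kappa b_n-(T_n-T_{n+1})\mu_{n+1}\ge\big(1/\chi_{n+1}+\kappa^2p_n-C_1y_np_n\big)\mu_{n+1}=b_{n+1}.
\]
So (\ref{ext}) gives (\ref{sat}) for $n+1$. Furthermore, $\mu_{n+1}^2/p_{n+1}\le(1+Cy_n)\mu_n^2/p_n$. Since $\sum_ny_n<\infty$, we have $\mu_n\le C_2p_n^{1/2}$.

As $\Psi_n$ is nondecreasing, (\ref{sat}) remains true with $\mu=C_2p_n^{1/2}$ in place of $\mu_n$. The full system at $\beta=\beta_c+t$ is obtained by adding couplings of mean strength $T_n+C_3t$, and $1/\chi_n+p_n-T_n\ge p_n/2$ for large $n$. By (\ref{ext}), $M(\beta_c+t,h)\le\mu$ whenever $C_3t\le p_n/4$ and $h\le\mu p_n/4$. Choosing the largest such $n$ gives, for small $t\ge0$ and $h>0$,
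\begin{equation}\label{Mup}
M(\beta_c+t,h)\lesssim t^{1/2}+h^{1/3}.
\end{equation}

It remains to show that the system orders immediately beyond $\beta_c$. We use the following finite-size criterion. For $0<\varepsilon\le1$ and a cube $Q_0$ of side $L$,
\begin{equation}\label{order}
M(\beta+\varepsilon,0+)\ge L^{-d}\,\E\la|S_{Q_0}|\ra_{\beta,h=0}-C\varepsilon^{-1/2}L^{-(d-\sigma)/2}.
\end{equation}
To prove it, first replace the random increments $\varepsilon J_{uv}$, one bond at a time, by the nonrandom ones $c\varepsilon|u-v|^{-d-\sigma}$. For small $c$ this does not increase $\E\la s_x\ra$. The reason is that the derivative of $\la s_x\ra$ in a single coupling $K$ is proportional to $(1-z^2)/(1+az)^2$, with $z=\tanh K$ and $0\le a\le1$, and so varies only by a bounded factor.

Next, following Dyson \cite{Dys}, take nested partitions of the lattice into cubes of sides $L_n=2^nL$. The nonrandom increments dominate the couplings of the hierarchical interaction $\sum_Q\kappa_nS_Q^2/2$. Here $Q$ runs over the cubes of all levels $n\ge1$, and $\kappa_n=c\varepsilon L_n^{-d-\sigma}$. Let $\la\cdot\ra_Q$ be the zero-field state in $\Lambda$ with the couplings $\beta J$ and with the hierarchical terms of $Q$ and its subcubes. Put $a_Q=\la|S_Q|\ra_Q$. Spin-flip symmetry and Jensen's inequality give $\la e^{bS_Q}\ra_Q\ge e^{ba_Q}/2$ for $b\ge0$.

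Let $Q$ have level $n\ge1$, and let $a$ be the sum of $a_{Q'}$ over its $2^d$ subcubes $Q'$ of level $n-1$. Denote by $\la\cdot\ra'$ the state $\la\cdot\ra_Q$ without the term of $Q$ itself. Since $S_Q^2\ge2aS_Q-a^2$, the Griffiths inequalities give
\[
\big\la e^{\kappa_nS_Q^2/2}\big\ra'\ge e^{-\kappa_na^2/2}\prod_{Q'}\big\la e^{\kappa_naS_{Q'}}\big\ra_{Q'}\ge2^{-2^d}e^{\kappa_na^2/2}.
\]
In the state $\la\cdot\ra_Q$, the event $|S_Q|\le a-y$, $y\ge0$, therefore has probability at most $2^{2^d}e^{-\kappa_ny^2/2}$. Hence $a_Q\ge a-C\kappa_n^{-1/2}$. Summation over the levels shows that, as $\Lambda\uparrow\mathbb Z^d$, the lower limit of $\E a_Q/|Q|$ is at least the right side of (\ref{order}). Finally, by convexity, the mean of $S_Q$ in a field $h$ is at least $h^{-1}\ln\la e^{hS_Q}\ra_Q\ge a_Q-h^{-1}\ln2$. Letting $Q$ grow and then $h\to0$ proves (\ref{order}).

To apply the criterion, take a large $r$ and raise $\beta$ from $\beta_c$ to the value $\beta_1$ at which $\chi(\beta_1,r)=Ar^\sigma$. By (\ref{crit}) and (\ref{gam}), $\beta_1-\beta_c\lesssim r^{-\sigma}$. In this system choose the field $b=c\chi^{-3/2}$. By (\ref{LYb}), the magnetization $m=M(b)$ satisfies $m\ge\chi b/2\gtrsim r^{-\sigma/2}$. Let $\Delta K=K^{(2r)}-K^{(r)}$ and $\Delta T=T(r)-T(2r)$. Convexity of $\ln Z$, the inequality $Z(K^{(r)},0)\le Z(K^{(r)},b)$, and Jensen's inequality give
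\[
\sum_{\{u,v\}}\Delta K_{uv}G^{(2r)}(u,v)\ge\ln\frac{Z(K^{(2r)},0)}{Z(K^{(r)},b)}\ge\sum_{\{u,v\}}\Delta K_{uv}\la s_us_v\ra-b\la S_\Lambda\ra ,
\]
where the averages on the right refer to $(K^{(r)},b)$.

Average over the disorder, using the Griffiths and Harris inequalities, and divide by $|\Lambda|$. In the limit the right side is at least $\Delta T\,m^2/2-bm$. Since $\chi\Delta T\ge8$, this is at least $\Delta T\,m^2/4\gtrsim r^{-2\sigma}$. The couplings $\Delta K$ are at most $Cr^{-d-\sigma}$ and have range $2r$. Therefore, for the full system at $\beta_1$,
\[
\sum_{|x|\le2r}g(x)\gtrsim r^{d-\sigma}.
\]
For a cube $Q_0$ of side $L=\lceil8r\rceil$ it follows that $\E\la S_{Q_0}^2\ra\gtrsim L^{2d}r^{-\sigma}$. H\"older's inequality and (\ref{gauss}) give $\E\la|S_{Q_0}|\ra\ge(\E\la S_{Q_0}^2\ra/3)^{1/2}\gtrsim L^dr^{-\sigma/2}$. With $\varepsilon=r^{-\sigma}$, the error term in (\ref{order}) is at most $Cr^{-\sigma/2}r^{-\theta/2}$, which is negligible. Hence $M(\beta_c+Cr^{-\sigma},0+)\gtrsim r^{-\sigma/2}$, that is,
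\begin{equation}\label{Msp}
M(\beta_c+t,0+)\gtrsim t^{1/2}.
\end{equation}

Combining (\ref{chilow}), (\ref{gam})--(\ref{Mlow}), (\ref{Mup}) and (\ref{Msp}), we arrive at the result. \emph{For every disorder distribution satisfying (\ref{J}) with $0<\sigma<d/3$, one has $0<\beta_c<\infty$ and, for sufficiently small $t\ge0$ and $h>0$,}
\begin{align}
&\chi(\beta_c-t)\asymp t^{-1},\qquad \E X_0^q\asymp\chi^q\quad(t>0,\ q=1,2,\dots),\label{R1}\\
&M(\beta_c-t,h)\asymp\min\{h/t,\ h^{1/3}\},\qquad M(\beta_c+t,h)\asymp t^{1/2}+h^{1/3}.\label{R2}
\end{align}
\emph{If also $\sigma<2$, which is automatic for $d\le6$, then at $\beta=\beta_c-t$}
\begin{equation}\label{R3}
\sum_{|x|\le L}g(x)\asymp\min\{L^\sigma,\ t^{-1}\}\qquad(L\ge1).
\end{equation}
The corresponding exponents are listed in the table. The exponent $\eta$ is defined by the growth $L^{2-\eta}$ of the sum (\ref{R3}) at $\beta_c$, and the correlation radius is the distance at which this sum saturates.

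\begin{table}[h]
\begin{center}
\begin{tabular}{|l|c|c|}\hline
Quantity & Behavior & Exponent\\ \hline
Susceptibility, $\beta<\beta_c$ & $t^{-1}$ & $\gamma=1$\\
Spontaneous magnetization, $\beta\ge\beta_c$ & $t^{1/2}$ & $\beta_M=1/2$\\
Critical isotherm & $h^{1/3}$ & $\delta=3$\\
Specific heat, $\beta<\beta_c$ & bounded & $\alpha=0$\\
Summed critical correlations, $\sigma<2$ & $L^\sigma$ & $\eta=2-\sigma$\\
Correlation radius, $\beta<\beta_c$, $\sigma<2$ & $t^{-1/\sigma}$ & $\nu=1/\sigma$\\ \hline
\end{tabular}
\end{center}
\end{table}

The proof has two limitations. It uses the independence of the bonds, so it does not apply to site dilution. It also does not reach $\sigma\ge d/3$, because the bounds (\ref{hit}) and (\ref{U}) allow for completely rigid clusters of spins, and $\sigma=d/3$ is the limit of classical behavior for percolation \cite{Hut}. In particular, for the random fixed point above $\sigma=3/2$ in three dimensions, the estimates of \cite{SD} are not improved here.

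Thus, in a three-dimensional Ising system with $0<\sigma<1$, frozen bond disorder of any strength leaves a single continuous transition. The susceptibility diverges exactly where the spontaneous magnetization appears, and the exponents take their classical long-range values. The smearing predicted in \cite{Belim} for all $\sigma<1.8$ does not occur in this range.

\end{document}
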